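\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\dto}{\dashrightarrow}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cS}{\mathcal S}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Nm}{Nm}

\title{Zariski dense orbits and noninvertible endomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Zariski dense orbit conjecture for surjective endomorphisms of projective varieties, in adelic form, is reduced in every dimension to endomorphisms that are \'etale in codimension one.
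When the smooth locus has virtually abelian fundamental group, it is reduced further to automorphisms.
The conjecture is proved unconditionally for ramified primitive endomorphisms, for all surjective endomorphisms of Mori dream spaces, and for all surjective endomorphisms of $\QQ$-factorial klt varieties that admit an int-amplified endomorphism.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\noindent
A dominant rational self-map with a nonconstant invariant rational function cannot have a Zariski dense orbit.
The {\em Zariski dense orbit conjecture} of Medvedev and Scanlon~\cite{ms} and of Amerik, Bogomolov, and Rovinsky~\cite{abr}, which extends a conjecture of Zhang~\cite{zhang}, says that over an algebraically closed field of characteristic zero this is the only obstruction.
Amerik and Campana~\cite{ac} proved it over~$\CC$; the difficulty lies with countable fields such as~$\overline\QQ$.
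For surjective endomorphisms of projective varieties it is known on surfaces, by Xie~\cite{xie} and Jia, Xie, and Zhang~\cite{jxz}, and on abelian varieties, by Ghioca and Scanlon~\cite{gs}.
Meng and Zhang have approached noninvertible endomorphisms through an equivariant minimal model program, obtaining in particular a reduction theorem for smooth threefolds~\cite{mz3}; see~\cite[Section~11]{survey} for a survey.

We prove here a reduction theorem that holds in all dimensions and allows arbitrary normal singularities.
It concerns the {\em adelic form} of the conjecture, a variant of the one introduced in~\cite{xie}, in which the point with dense orbit must also satisfy finitely many prescribed $p$-adic open conditions (Definition~\ref{def:adelic}).
An endomorphism is {\em quasi-\'etale} if it is \'etale in codimension one, and {\em ramified} otherwise.

\begin{theorem*}
Suppose $f$ is a surjective endomorphism of a normal projective variety~$X$ of dimension~$d$.
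The adelic form of the conjecture holds for~$f$ in each of the following situations:
\begin{itemize}
\item[(a)] $f$ is ramified, and the adelic form holds for quasi-\'etale endomorphisms in dimension less than~$d$;
\item[(b)] $f$ is noninvertible, the smooth locus of~$X$ has virtually abelian \'etale fundamental group, and the adelic form holds for automorphisms in dimension less than~$d$.
\end{itemize}
\end{theorem*}

A more precise statement is Theorem~\ref{main}.
The hypothesis on the fundamental group holds for rationally connected manifolds, and for smooth~$X$ a conjecture of Campana would make it superfluous (Remark~\ref{rem:campana}).
We do not settle the conjecture for automorphisms.
We do, however, obtain it unconditionally, in every dimension, in three cases:
\begin{itemize}
\item $f$ is ramified and primitive, or more generally has no quasi-\'etale factor of dimension at least three (Corollary~\ref{cor:primitive});
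\item $X$ is a Mori dream space, for example a Fano manifold, and $f$ is arbitrary (Corollary~\ref{cor:mds});
\item $X$ is $\QQ$-factorial klt and admits some int-amplified endomorphism, and $f$ is arbitrary (Corollary~\ref{cor:intamp}).
\end{itemize}

The proof has an arithmetic half and a geometric half.
Call a periodic subvariety {\em full} if an iterate of~$f$ has the same degree on it as on~$X$.
In Section~\ref{sec:full} we show that, given an equivariant fibration, dense orbits in the base lift to orbits whose closures are full.
This combines $p$-adic interpolation of iterates, due to Bell, Ghioca, and Tucker~\cite{bgt}, Amerik~\cite{amerik}, and Poonen~\cite{poonen}, with Hilbert's irreducibility theorem on a high power of a fibre.
It then remains to find a fibration whose base is not dominated by proper full subvarieties.
For this we measure curves by the inverse iterates of an ample class.
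Ramification, through the bend-and-break theorem of Miyaoka and Mori~\cite{mm}, produces covering families of arbitrarily small curves, while a full subvariety contains every sufficiently small curve that it meets.
The quotient by small curves, in the sense of Campana~\cite{campana81}, is the fibration we need.

\bigskip
\section{Preliminaries on dense orbits}

\noindent
We work over an algebraically closed field~$k$ of finite transcendence degree over~$\QQ$; the conjecture reduces to this case.
Varieties are irreducible.
A {\em field of definition} for a variety is a finitely generated subfield $K\subseteq k$, with algebraic closure~$k$, together with a model over~$K$.
We write $X_\reg$ for the smooth locus and $\pi_1$ for the \'etale fundamental group.

\begin{definition}
A {\em system} $(X,f)$ is a normal projective variety with a surjective, and hence finite, endomorphism.
A {\em fibration} $\pi:(X,f)\dto(B,g)$ between systems is a dominant rational map such that $\pi f=g\pi$ and $k(B)$ is algebraically closed in $k(X)$.
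We then call $(B,g)$ a {\em factor} of $(X,f)$.
\end{definition}

\begin{definition}
\label{def:adelic}
Suppose $K$ is a field of definition for a variety~$X$, and we are given finitely many embeddings $\tau_i:K\to\CC_{p_i}$ and nonempty $p_i$-adically open sets $U_i\subseteq X_{\tau_i}(\CC_{p_i})$.
The associated {\em adelic set} consists of those $x\in X(k)$ such that, for each~$i$, some extension of~$\tau_i$ to~$k$ takes~$x$ into~$U_i$.

A system has {\em enough dense orbits} if every adelic set contains a point with Zariski dense orbit.
The {\em adelic form} of the conjecture asserts that a system with no nonconstant invariant rational function has enough dense orbits.
\end{definition}

Adelic sets are basic open sets for Xie's adelic topology, so our adelic form follows from his and implies the original conjecture.
By enlarging~$K$, extending the~$\tau_i$, and shrinking the~$U_i$, we can replace an adelic set by a smaller one that lies in any given dense Zariski open set.

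\begin{remark}
\label{rem:formal}
\begin{itemize}
\item[(a)]
Neither the existence of a nonconstant invariant rational function, nor that of enough dense orbits, is affected by passing to an iterate or to a birationally conjugate system.
In the latter case, compare orbits on the graph of the conjugacy.
\item[(b)]
Suppose $(X',f')\to(X,f)$ is finite, surjective, and equivariant.
If $f'$ has enough dense orbits then so has~$f$.
If $f'$ has a nonconstant invariant rational function then so has~$f$, since the coefficients of its minimal polynomial over $k(X)$ are invariant.
\end{itemize}
\end{remark}

We use Hilbert's irreducibility theorem in the following form~\cite[Chapter~9]{lang}.
If $L$ is finitely generated over~$\QQ$ and $Z\to\mathbb A^e_L$ is a dominant generically finite morphism of $L$-varieties, then the fibre is a single closed point over a Zariski dense subset of~$\ZZ^e$.

\begin{lemma}
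\label{hilbert}
Suppose $u:F'\to F$ is a finite surjective morphism of varieties, with field of definition~$L$.
Every adelic subset of $F'(k)$ contains a point~$x$ such that $u^{-1}(u(x))$ consists of $\deg u$ points, all conjugate over $L(u(x))$.
In particular, adelic sets are nonempty.
\end{lemma}

\begin{proof}
We are free to enlarge~$L$, so we may assume that the adelic set is given by data $(L,\tau_i,U_i)$.
Enlarging it again, we find smooth points $x_i\in F'(L)$, at which~$u$ is \'etale, with $\tau_i(x_i)\in U_i$.
Choose, over~$L$, an affine open $F_0\subseteq F$ containing the points $u(x_i)$, and a morphism $t:F_0\to\mathbb A^e$ that is \'etale and vanishes at each of them.
By the inverse function theorem, if~$M$ is sufficiently divisible then the fibre of $tu$ over any $a\in M\ZZ^e$ has a point in each~$U_i$.
Hilbert's theorem, applied to $tu/M$, gives such an~$a$ over which $t$ and $tu$ are finite \'etale and the fibre of $tu$ is a single conjugacy class over~$L$.
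Any~$x$ in that fibre belongs to the adelic set.
Finally, an $L$-automorphism of~$k$ that takes~$x$ to another point of $u^{-1}(u(x))$ fixes $u(x)$.
\end{proof}

The next fact comes from~\cite{amerik,poonen}; this formulation is in~\cite[Section~3]{xie}.

\begin{fact}
\label{flow}
Given a system $(X,f)$, there are a field of definition~$K$, a prime~$\ell$, an embedding $\tau:K\to\CC_\ell$, an integer $N\geq1$, and an open set $V\subseteq X_\reg(\CC_\ell)$ analytically isomorphic to the closed unit polydisc, with the following property.
The valuation ring $\mathcal O$ of $\CC_\ell$ has a rigid analytic action $\Phi:\mathcal O\times V\to V$ such that $\Phi(n,-)=f^{Nn}|_V$ for all $n\geq0$.
\end{fact}

\begin{lemma}
\label{smooth}
Suppose that $N=1$ in Fact~\ref{flow}, and that an extension of~$\tau$ takes $x\in X^r(k)$ into~$V^r$.
Let $Y\subseteq X^r$ be the closure of the orbit of~$x$ under the diagonal action of~$f$.
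Then $Y$ is irreducible and is also the closure of the orbit of $f(x)$.
Moreover, $Y$ is smooth, and $f|_Y$ is \'etale, at every point of the orbit.
\end{lemma}

\begin{proof}
A proper analytic subset of the closed unit disc is finite.
So every infinite subset of the orbit has the same Zariski closure as $\Phi(\mathcal O,x)$, and this closure is irreducible.
Given~$z$ in the orbit, choose $n\geq1$ such that $Y$ is smooth at $f^n(z)$.
As $f^n$ is an analytic automorphism of~$V^r$, it is \'etale at~$z$ as a self-map of~$X^r$.
Hence $\widehat{\mathcal O}_{Y,f^n(z)}\to\widehat{\mathcal O}_{Y,z}$ is surjective.
Its source is a domain of the same dimension as its target, so it is an isomorphism.
Thus $Y$ is smooth along the whole orbit, and the same argument now applies with $n=1$.
\end{proof}

To remain among regular endomorphisms we use Nakayama's Chow reduction~\cite{nakayama}.
We include the short proof.

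\begin{lemma}
\label{chow}
Suppose $(X,f)$ is a system and $k\subseteq E\subseteq k(X)$ is a field, algebraically closed in $k(X)$, with $f^*E\subseteq E$.
Then there is a fibration $\pi:(X,f)\dto(B,g)$ with $k(B)=E$, such that $\pi_1(B_\reg)$ is a quotient of $\pi_1(X_\reg)$.
\end{lemma}

\begin{proof}
Take the closure, in the Chow variety of~$X$, of the set of general fibres of the rational map defined by~$E$, and let~$B$ be its normalisation.
Write $Z_b$ for the cycle attached to $b\in B$, and $g$ for the induced rational self-map of~$B$.
There is $\delta\geq1$ with $f_*Z_b=\delta Z_{g(b)}$ for general~$b$.
By specialisation, $f_*Z_b=\delta Z_{b'}$ for every $(b,b')$ in the closure of the graph of~$g$.
That closure is therefore finite and birational over the normal variety~$B$, so $g$ is a morphism.

The fibres over~$B$ of the graph of~$\pi$ lie in the supports of the~$Z_b$, which all have the same dimension.
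So each prime divisor of~$X$ dominates either~$B$ or a prime divisor of~$B$.
Hence $\pi$ restricts to a morphism $U\to B_\reg$, where $U\subseteq X_\reg$ has complement of codimension at least two.
By purity $\pi_1(U)=\pi_1(X_\reg)$, and this surjects onto $\pi_1(B_\reg)$ because the generic fibre is geometrically irreducible.
\end{proof}

\bigskip
\section{Full subvarieties}
\label{sec:full}

\noindent
This section gives a criterion for lifting dense orbits along a fibration.
Recall that, under a finite surjective morphism of varieties of degree~$D$, a normal point of the target has at most~$D$ preimages, and the morphism is \'etale over that point if it has exactly~$D$.

\begin{definition}
Suppose $(X,f)$ is a system.
A closed subvariety $Y\subseteq X$ is {\em full} if, for some $N\geq1$, we have $f^N(Y)=Y$ and $\deg(f^N|_Y)=\deg f^N$.
\end{definition}

\begin{remark}
\label{rem:full}
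In that case, let~$n$ be a multiple of~$N$.
A general point of~$Y$ has $\deg f^n$ preimages in~$Y$, so it has no others, and $f^n$ is \'etale over it.
By going-down, every component of $f^{-n}(Y)$ dominates~$Y$.
Hence $f^{-n}(Y)=Y$.
\end{remark}

\begin{lemma}
\label{reldeg}
Suppose $Y\to B$ is a dominant morphism of varieties that is equivariant for finite surjective endomorphisms $f$ and~$g$.
Then $f$ maps each irreducible component of a general fibre onto its image with degree
$$\delta(Y):=\deg(f|_Y)/\deg g.$$
In particular, $\delta(Y)$ is an integer.
\end{lemma}

\begin{proof}
Let $E$ be the algebraic closure of $k(B)$ in $k(Y)$.
The degree in question is $[k(Y):E\cdot f^*k(Y)]$.
Now $f^*E\subseteq E$, and comparing both fields with $g^*k(B)$ shows that $[E:f^*E]=\deg g$.
As $f^*E$ is algebraically closed in $f^*k(Y)$, it follows that $[E\cdot f^*k(Y):f^*k(Y)]=\deg g$.
\end{proof}

The orbit closure of a point~$y$ is defined over any field over which $f$ and~$y$ are defined.
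So if it contains one preimage of~$y$, it contains all the conjugates of that preimage.
Once a point of the base has been fixed, however, Lemma~\ref{hilbert} only controls the preimages in a single fibre, and these do not suffice to detect fullness.

\begin{example}
Let $g$ be an endomorphism of~$\PP^1$ of degree at least two, and consider $g\times g$ on $\PP^1\times\PP^1$, fibred by the first projection.
The invariant curve $\{(b,x):b=g(x)\}$ contains every preimage of $(g(b),b)$ that lies over~$b$.
But it is not full.
\end{example}

We get around this by choosing many points at once.

\begin{proposition}
\label{prop:full}
Suppose $\pi:(X,f)\dto(B,g)$ is a fibration and $(B,g)$ has enough dense orbits.
Then every adelic subset of $X(k)$ contains a point whose orbit closure, under some iterate of~$f$, is a full subvariety dominating~$B$.
\end{proposition}

\begin{proof}
Replace~$X$ by the normalised graph of~$\pi$, and shrink the adelic set into the locus where this changes nothing.
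So we may assume that~$\pi$ is a morphism.
Passing to an iterate, we may also assume that $N=1$ in Fact~\ref{flow}.
Let the adelic set be given by $(K,\tau_i,U_i)$.
Enlarge~$K$ so that everything is defined over it, and add to these data a pair $(\tau_0,U_0)$, with $\tau_0$ extending~$\tau$ and $U_0\subseteq V$.

Let $\delta:=\deg f/\deg g$, and fix $r\geq1$ such that
\begin{equation}
\label{eq:r}
(\delta-1)^r\deg g<\delta^r.
\end{equation}
For $b$ in a dense open subset of~$B$, both $b$ and $g(b)$ are smooth points, and $f:X_b\to X_{g(b)}$ is a finite surjection of degree~$\delta$ between integral fibres.
Shrink the~$U_i$ so that they lie over this subset and in the locus where $\pi$ is smooth.
The sets $\pi(U_i)$ are then open, and the adelic set they define contains a point~$b$ with dense orbit.
Let $L:=K(b)$, and extend each~$\tau_i$ to~$L$ so that it takes~$b$ into $\pi(U_i)$.

Apply Lemma~\ref{hilbert} to $f:X_b^r\to X_{g(b)}^r$ and the open sets $(U_i\cap X_b)^r$.
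We obtain $x=(x_1,\dots,x_r)$ such that $y:=f(x)$ has $\delta^r$ preimages in~$X_b^r$, all conjugate over $L(y)$.
Each~$x_j$ is in our adelic set, and Lemma~\ref{smooth} applies to~$x$ and to each~$x_j$.
Let $Y_j$ be the orbit closure of~$x_j$.
It is irreducible, it satisfies $f(Y_j)=Y_j$, and it dominates~$B$.
Being also the orbit closure of $f(x_j)$, it is defined over $L(y)$.

\begin{claim}
$P:=Y_1\times_B\cdots\times_BY_r$ is smooth at~$x$ and at~$y$.
\end{claim}

\begin{proof}[Proof of Claim]
By generic smoothness there is~$n$ such that $g^n(b)$ is a smooth point and $\pi|_{Y_j}$ is smooth at $f^n(x_j)$.
By Lemma~\ref{smooth}, the map $g^n\pi|_{Y_j}=\pi f^n|_{Y_j}$ has surjective differential at the smooth point~$x_j$.
As $b$ is a smooth point of~$B$, the same is true of $\pi|_{Y_j}$.
So $P\to B$ is smooth at~$x$.
The argument for~$y$ is identical.
\end{proof}

The orbit closure of~$x$ is irreducible, lies in~$P$, and contains~$y$.
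So the unique irreducible component~$W$ of~$P$ through~$x$ is also the unique component through~$y$.
It follows that $W$ dominates~$B$, that $f(W)=W$, and that $W$ is defined over $L(y)$.
Hence $W$ contains all $\delta^r$ conjugates of~$x$ over $L(y)$.
They all map to the smooth point~$y$ of~$W$, and so $\delta^r\leq\deg(f|_W)$.

On the other hand, a component of a general fibre of $W\to B$ is a product of components of fibres of the~$Y_j$.
Lemma~\ref{reldeg} therefore gives
$$\delta^r\leq\deg(f|_W)=\deg g\cdot\prod_{j=1}^r\delta(Y_j).$$
Each $\delta(Y_j)$ is an integer, and is at most~$\delta$ because $X$ is normal.
By~\eqref{eq:r}, some $\delta(Y_j)$ equals~$\delta$.
That~$Y_j$ is full.
\end{proof}

\begin{definition}
A fibration $\pi:(X,f)\dto(B,g)$ is {\em tight} if it is defined on a dense open $X^\circ\subseteq X$ such that $X$ is the only full subvariety~$Y$ for which $\pi(Y\cap X^\circ)$ is dense in~$B$.
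\end{definition}

\begin{corollary}
\label{cor:tight}
If $(X,f)\dto(B,g)$ is tight and $(B,g)$ has enough dense orbits, then so has $(X,f)$.
\end{corollary}

\begin{proof}
Shrink the given adelic set into~$X^\circ$ and apply Proposition~\ref{prop:full}.
\end{proof}

\bigskip
\section{Relative polarisations}

\noindent
Before constructing tight fibrations in general, we treat the fibrations of relative Picard number one that come from birational geometry.
In the following proposition, the case $q=1$ is related to the results of Ghioca and Xie on skew-linear maps~\cite{gx} and of Kamensky and Moosa on isotrivial dynamics~\cite{km}.

\begin{proposition}
\label{prop:polarised}
Suppose the fibration $\pi:(X,f)\to(B,g)$ is a morphism, and there are an ample divisor~$H$ and a number~$q$ with $f^*H\cdot C=qH\cdot C$ for every curve~$C$ contracted by~$\pi$.
If $f$ has no nonconstant invariant rational function and $(B,g)$ has enough dense orbits, then $(X,f)$ has enough dense orbits.
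\end{proposition}

\begin{proof}
By Remark~\ref{rem:formal} we may assume that the relative dimension~$e$ is positive.
Suppose $Y$ is $f^N$-invariant and dominates~$B$, with relative dimension~$e'$.
All components of general fibres of $Y\to B$ have the same $H$-degree, so by the projection formula $f^N$ has degree $q^{Ne'}$ on each of them.
Taking $Y=X$ shows that $q\geq1$.
If $q>1$, then Lemma~\ref{reldeg} shows that $Y$ can only be full when $e'=e$.
So $\pi$ is tight and Corollary~\ref{cor:tight} applies.

Suppose $q=1$, and take~$H$ very ample.
Let $\Sigma_m$ be the set of points on whose orbit some nonzero section of $mH$ vanishes.
It is closed, being the projection of a closed subset of $|mH|\times X$, and $f(\Sigma_m)\subseteq\Sigma_m$.

We first check, by a standard argument going back to Rosenlicht, that $\Sigma_m\neq X$.
Otherwise, the subspace $I\subseteq H^0(X,mH)\otimes k(X)$ of sections vanishing on the orbit of the generic point is nonzero.
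Applying $f^*$ to the coefficients gives the space of sections vanishing on the orbit of its image.
This space contains~$I$ and has the same dimension, so it equals~$I$.
Thus $I$ defines an invariant rational map from~$X$ to a Grassmannian.
That map is nonconstant, since no nonzero section over~$k$ vanishes at the generic point.
This contradicts our hypothesis.

Given an adelic set, choose, as in the proof of Proposition~\ref{prop:full}, a point~$b$ with dense orbit such that $X_b$ is integral of dimension~$e$ and the given set contains an adelic subset of $X_b(k)$.
On~$X_b$ we have $f^{n*}H\equiv H$ for all~$n$.
The graphs of the morphisms $f^n:X_b\to X$ therefore all have the same Hilbert polynomial, so the closure~$T$ of this set of morphisms in $\operatorname{Hom}(X_b,X)$ is of finite type.
The orbit closure of $x\in X_b$ is the closure of $\{t(x):t\in T\}$.
These sets form a constructible family, so there is a single~$m$ such that every $x\in X_b$ whose orbit is not dense lies in~$\Sigma_m$.

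Now $\bigcup_nf^n(X_b)$ contains the fibres over a dense subset of~$B$, and so is dense in~$X$.
Hence $X_b\not\subseteq\Sigma_m$.
Our adelic set therefore meets $X_b\setminus\Sigma_m$, as desired.
\end{proof}

When $B$ is a point and $q>1$, the first paragraph of the proof gives Zhang's conjecture~\cite{zhang} on polarised endomorphisms.
The next two corollaries put no positivity condition on~$f$.

\begin{corollary}
\label{cor:mds}
The adelic form of the conjecture holds for every system $(X,f)$ such that the nef cone of~$X$ is generated by finitely many semiample classes.
In particular, it holds on Mori dream spaces.
\end{corollary}

\begin{proof}
The closed cone of curves is polyhedral, so after iterating we may assume that $f_*$ preserves each of its faces.
Choose a maximal chain of faces $0=F_0\subset\dots\subset F_\rho$.
Each~$F_i$ is cut out by a semiample divisor, and so has a contraction $X\to X_i$ with $X_i$ normal.
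By the rigidity lemma, $f$ descends to each~$X_i$, and we obtain fibrations
$$X=X_0\to X_1\to\dots\to X_\rho=\operatorname{Spec}k.$$
The curves contracted by $X_i\to X_{i+1}$ have classes in the image of $F_{i+1}$, and so are numerically proportional.
Hence, if $f$ has no nonconstant invariant rational function, Proposition~\ref{prop:polarised} applies at each step.
\end{proof}

Recall that an endomorphism~$h$ is {\em int-amplified} if $h^*H-H$ is ample for some ample~$H$.

\begin{corollary}
\label{cor:intamp}
Suppose $X$ is a $\QQ$-factorial klt projective variety admitting an int-amplified endomorphism.
The adelic form of the conjecture holds for every surjective endomorphism~$f$ of~$X$.
\end{corollary}

\begin{proof}
By a theorem of Meng and Zhang~\cite{mz}, there is a sequence $X=X_0\dto\cdots\dto X_r$ of flips, divisorial contractions, and Fano contractions of extremal rays, along which an iterate of~$f$ descends to endomorphisms.
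Moreover, the last of these lifts to an abelian variety that is a finite cover of~$X_r$.
The adelic form holds on abelian varieties by~\cite[Theorem~1.5]{jsxz}.
Now apply Remark~\ref{rem:formal} to the cover and to the birational steps, and Proposition~\ref{prop:polarised} to the Fano contractions.
\end{proof}

\bigskip
\section{Small curves}

\noindent
We now show that every ramified system has a tight fibration onto a system of smaller dimension.
Fix a system $(X,f)$ of dimension~$d$ and a very ample divisor~$H$.

The composite of $f^*$ with the norm $\Nm_f$ is multiplication by $\deg f$ on $\Pic(X)$.
So $f^*$ is an isogeny of the abelian variety $\Pic^0(X)$.
It is also bijective on $\operatorname{NS}(X)_\QQ$, and hence on $\Pic(X)_\QQ$.
We therefore have ample classes
$$H_n:=(f^{n*})^{-1}H=\Nm_{f^n}(H)/\deg f^n.$$

\begin{definition}
The {\em size} of an effective $1$-cycle $\Gamma$ is $|\Gamma|:=\inf_{n\geq0}H_n\cdot\Gamma$.
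By a {\em covering family} we mean an irreducible closed subvariety of the Chow variety that parametrises connected effective $1$-cycles whose supports cover~$X$.
\end{definition}

Size is constant on a covering family, and each component of~$\Gamma$ has size at most~$|\Gamma|$.
Since $H_{n+1}\cdot f_*\Gamma=H_n\cdot\Gamma$, we also have $|f_*\Gamma|\leq|\Gamma|$.

\begin{lemma}
\label{small}
If $f$ is ramified then there are covering families of arbitrarily small size.
\end{lemma}

\begin{proof}
We use the theorem of Miyaoka and Mori~\cite{mm}, in the form~\cite[II.5.8]{kollar}.
If $u:C\to X_\reg$ is a morphism from a smooth projective curve with $\deg u^*K_X<0$, and $M$ is nef, then through each point of $u(C)$ there passes a rational curve~$\Gamma$ with
$$M\cdot\Gamma\leq 2d\,\frac{\deg u^*M}{-\deg u^*K_X}.$$

Let $R\neq0$ be the ramification divisor of~$f$.
That of~$f^n$ is $R_n=\sum_{j<n}f^{j*}R$, a sum of~$n$ nonzero effective Weil divisors.
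So $R_n\cdot H^{d-1}\geq n$.
Let $C$ be a general intersection of $d-1$ members of~$|H|$.
It avoids the singular locus of~$X$ and its preimage under~$f^n$, as these have codimension at least two.
With $u:=f^n|_C$ and $c:=K_X\cdot H^{d-1}$, we have
$$-\deg u^*K_X=R_n\cdot H^{d-1}-c\geq n-c
\qquad\text{and}\qquad
\deg u^*H_n=H^d.$$
Thus, for $n>c$, a dense set of points lie on curves of $H_n$-degree at most $2dH^d/(n-c)$.
These curves belong to finitely many irreducible families, so the closure of one of them is a covering family.
Now let $n\to\infty$.
\end{proof}

\begin{lemma}
\label{gap}
Suppose $Y$ is full.
There is $\epsilon>0$ such that every irreducible curve of size less than~$\epsilon$ that meets~$Y$ is contained in~$Y$.
\end{lemma}

\begin{proof}
Let $I$ be the ideal sheaf of~$Y$, and choose~$m$ such that $I(mH)$ is globally generated.
Since $X$ is normal its local rings are analytically irreducible, so the symbolic and adic topologies of~$I$ agree~\cite{schenzel}.
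By Swanson's theorem~\cite{swanson} they are then linearly equivalent: there is $h\geq1$ such that $I^{(hD)}\subseteq I^D$ for all~$D$.

Let $N$ witness fullness, let~$n$ be a multiple of~$N$, and set $D:=\deg f^n$.
Suppose the irreducible curve~$\Gamma$ meets~$Y$ and has a point $z\notin Y$.
The finite set $f^{-n}(z)$ is disjoint from~$Y$, so some section~$s$ of $I(mH)$ vanishes nowhere on it.
Its norm $s':=\Nm_{f^n}(s)$ is a section of a line bundle of class $mDH_n$, and $s'(z)\neq0$.

By Remark~\ref{rem:full}, \'etale locally at a general point of~$Y$, the section~$s'$ is a product of~$D$ factors that each vanish on~$Y$.
So $s'$ lies in $I^{(D)}$, and hence $(s')^h$ lies in $I^{(hD)}\subseteq I^D$.
On the normalisation of~$\Gamma$, therefore, $(s')^h$ is a nonzero section that vanishes to order at least~$D$ at some point.
This gives $hmD\,(H_n\cdot\Gamma)\geq D$, that is, $H_n\cdot\Gamma\geq1/(hm)$.

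To deal with the remaining values of~$n$, choose $c>0$ such that $H_j-cH$ is nef for $0\leq j<N$.
Then $H_{n+j}-cH_n$ is nef as well, and so $|\Gamma|\geq c/(hm)$.
\end{proof}

Given a finite set~$\cS$ of covering families, say that two points are {\em $\cS$-equivalent} if they are joined by a connected chain of members of these families.
We need Campana's quotient theorem~\cite{campana81}; see~\cite[IV.4.16]{kollar}.
It provides a dense open $X_\cS\subseteq X$, and a proper morphism $X_\cS\to B_\cS$ with connected fibres, each fibre of which is an $\cS$-equivalence class.
We write $E_\cS:=k(B_\cS)$.
This field consists of the rational functions that are constant on general classes, and it is algebraically closed in $k(X)$.

\begin{proposition}
\label{prop:ramified}
If $f$ is ramified then there is a tight fibration $(X,f)\dto(B,g)$ such that $\dim B<d$ and $\pi_1(B_\reg)$ is a quotient of $\pi_1(X_\reg)$.
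\end{proposition}

\begin{proof}
Fix $\epsilon>0$, and let $\cS$ range over finite sets of covering families of size less than~$\epsilon$.
Enlarging~$\cS$ can only shrink~$E_\cS$.
So there is a smallest of these fields, $E_\epsilon$, namely the one of least transcendence degree.
By Lemma~\ref{small}, $E_\epsilon\neq k(X)$.

Choose~$\cS$ with $E_\cS=E_\epsilon$, and let $\cS':=\cS\cup f_*\cS$.
Its families still have size less than~$\epsilon$, so $E_{\cS'}=E_\epsilon$.
As $f$ maps $\cS$-classes into $\cS'$-classes, we obtain $f^*E_\epsilon\subseteq E_\epsilon$.

The fields $E_\epsilon$ increase as $\epsilon$ decreases.
Considering transcendence degree again, they equal a fixed field~$E$ for all small~$\epsilon$.
Let $\pi:(X,f)\dto(B,g)$ be the fibration that Lemma~\ref{chow} attaches to~$E$.
Then $\dim B<d$, and it remains to prove tightness.

Let $X^\circ$ be the domain of~$\pi$, and suppose $Y$ is full with $\pi(Y\cap X^\circ)$ dense.
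Take $\epsilon$ so small that Lemma~\ref{gap} applies to~$Y$ and $E_\epsilon=E$.
The general fibres of~$\pi$ are then $\cS$-classes, for some set~$\cS$ of families of size less than~$\epsilon$.
Applying Lemma~\ref{gap} successively to the components of a chain, we see that $Y$ contains every $\cS$-class that it meets.
So $Y$ contains the general fibre of~$\pi$, and $Y=X$.
\end{proof}

\bigskip
\section{Reduction to automorphisms}

\noindent
In the quasi-\'etale case Lemma~\ref{small} is not available, and we use deck transformations in place of small curves.
Self-covers all of whose iterates are Galois were studied by van Limbeek~\cite{vl}.

\begin{proposition}
\label{prop:etale}
Suppose $(X,f)$ is quasi-\'etale, $\deg f>1$, and $\pi_1(X_\reg)$ is virtually abelian.
Then there are a finite equivariant cover $(X',f')\to(X,f)$ and a tight fibration $(X',f')\dto(B,g)$, such that $\dim B<\dim X$ and $\pi_1(B_\reg)$ is abelian.
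\end{proposition}

\begin{proof}
By purity, $f$ is \'etale over $X_\reg$, and $f^{-1}(X_\reg)$ is an open subset of $X_\reg$ whose complement has codimension at least two.
So $f$ induces a continuous endomorphism of $\Pi:=\pi_1(X_\reg)$, up to conjugation.
Let $m$ be the index of an open normal abelian subgroup of~$\Pi$, and let $\Lambda$ be the closed subgroup generated by all $m$th powers.
Then $\Lambda$ is abelian and is preserved by every continuous endomorphism.
It is open because $\Pi$ is topologically finitely generated.
Hence $f$ lifts to an endomorphism~$f'$ of the normalisation~$X'$ of~$X$ in the corresponding cover.
This~$f'$ is quasi-\'etale of the same degree as~$f$, and $\pi_1(X'_\reg)$ is abelian.
So we may assume that $\Pi$ is abelian.

Each $f^n$ is now a Galois cover, and the deck groups form a strictly increasing chain $G_1\subset G_2\subset\cdots$ of finite groups of automorphisms of~$X$.
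They fix the ample class $H=f^{n*}H_n$, and the automorphisms fixing an ample numerical class form an algebraic group.
Let $G$ be the Zariski closure of $\bigcup_nG_n$ in that group.
Then $\dim G>0$, and
$$k(X)^G=\bigcap_nk(X)^{G_n}=\bigcap_nf^{n*}k(X).$$
This field is preserved by~$f^*$, and hence so is its algebraic closure in $k(X)$, which is $k(X)^{G^0}$.
Let $\pi:(X,f)\dto(B,g)$ be the fibration that Lemma~\ref{chow} attaches to the latter field.
Then $\dim B<\dim X$ and $\pi_1(B_\reg)$ is abelian.

By Rosenlicht's theorem there is a dense open~$X^\circ$ on which the fibres of~$\pi$ are $G^0$-orbits.
By Remark~\ref{rem:full}, a full subvariety~$Y$ is preserved by $G_n$ for infinitely many~$n$, and hence by~$G$.
So if $\pi(Y\cap X^\circ)$ is dense then $Y=X$.
\end{proof}

We can now prove the theorem stated in the Introduction.

\begin{theorem}
\label{main}
Suppose $(X,f)$ is a system with no nonconstant invariant rational function.
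\begin{itemize}
\item[(a)]
There is a quasi-\'etale factor $(B,g)$ of $(X,f)$ such that, if $(B,g)$ has enough dense orbits, then so has $(X,f)$.
If $f$ is ramified then $\dim B<\dim X$.
\item[(b)]
Suppose $\pi_1(X_\reg)$ is virtually abelian.
There is an automorphism~$h$ of a normal projective variety~$Z$, with no nonconstant invariant rational function, such that, if $(Z,h)$ has enough dense orbits, then so has $(X,f)$.
If $\deg f>1$ then $\dim Z<\dim X$.
\end{itemize}
\end{theorem}

\begin{proof}
Both parts are by induction on $\dim X$.
The absence of nonconstant invariant rational functions is inherited by factors and, by Remark~\ref{rem:formal}, by finite covers.

For~(a), if $f$ is quasi-\'etale we take $B=X$.
Otherwise Proposition~\ref{prop:ramified} gives a tight fibration onto a system of smaller dimension.
Apply the induction hypothesis to that system, and then Corollary~\ref{cor:tight}.

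For~(b), if $\deg f=1$ then $f$ is an automorphism, as $X$ is normal, and we take $Z=X$.
Otherwise, Proposition~\ref{prop:ramified} or Proposition~\ref{prop:etale} gives a tight fibration from~$X$, or from a finite equivariant cover of~$X$, onto a system $(B,g)$ of smaller dimension with $\pi_1(B_\reg)$ virtually abelian.
Let $(Z,h)$ be obtained from $(B,g)$ by induction.
If $(Z,h)$ has enough dense orbits then so has $(B,g)$, and hence so has $(X,f)$, by Corollary~\ref{cor:tight} and Remark~\ref{rem:formal}.
\end{proof}

Recall that $f$ is {\em primitive} if it preserves no rational fibration with base of dimension strictly between $0$ and $\dim X$.

\begin{corollary}
\label{cor:primitive}
The adelic form of the conjecture holds for every system that has no quasi-\'etale factor of dimension at least three.
In particular, it holds for every ramified primitive endomorphism.
\end{corollary}

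\begin{proof}
The factor in Theorem~\ref{main}(a) has dimension at most two.
The adelic form holds for curves by Proposition~\ref{prop:polarised}, and for normal projective surfaces by~\cite{xie,jxz}.
\end{proof}

\begin{remark}
\label{rem:campana}
If $X$ is smooth and $f$ has no nonconstant invariant rational function, then $X$ is special in the sense of Campana, by~\cite{ac}.
Campana's abelianity conjecture~\cite{campana04} asserts that special manifolds have virtually abelian fundamental group.
Granting it, Theorem~\ref{main}(b) reduces the adelic form of the conjecture for all endomorphisms of smooth projective varieties to the case of automorphisms.
\end{remark}

\end{document}
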